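\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Barriers and uniruling for arbitrary Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Biran and Cornea \cite{BC} discovered that a monotone Lagrangian $L$ in a symplectic manifold $M$ with many rational curves tends to bound holomorphic disks smaller than these curves, and that this limits the size both of $L$ and of $M\setminus L$. Their theorem requires the Floer homology of $L$ to be non-zero and, in its strongest form, to be as large as possible. We prove that their size estimates hold with no assumption on Floer homology, and that the estimate for the complement holds even without monotonicity. In particular, \emph{every closed Lagrangian submanifold of $\C P^n$ is a barrier}, and our bound on the Gromov width of its complement is sharp. We also give a counterexample to the intersection conjecture of \cite{BC}.

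\subsection{Setting}\label{sb:setting}
Throughout, $(M^{2n},\omega)$ is closed, connected and semipositive: no $A\in\pi_2(M)$ has $\omega(A)>0$ and $3-n\le c_1(A)<0$. This covers all monotone manifolds and all manifolds of dimension at most six. Lagrangians are closed, connected and embedded.

As in \cite{BC}, $L$ is \emph{monotone} if $\omega=\eta\mu$ on $\pi_2(M,L)$, where $\eta>0$ and $\mu$ is the Maslov index, and if the minimal Maslov number $N_L$ is at least $2$. A monotone $L$ is \emph{narrow} if its Floer homology over $\Lambda=\Z_2[t^{-1},t]$, $|t|=-N_L$, vanishes. It is \emph{wide} if this homology is isomorphic to $H_*(L;\Z_2)\otimes\Lambda$.

Let $\J$ be the space of $\omega$-tame almost complex structures, with the $C^\infty$ topology. By a \emph{$J$-curve} we mean a non-constant $J$-holomorphic sphere, or a non-constant $J$-holomorphic disk with boundary on $L$. For spheres we put $\mu=2c_1$. A disk is said to pass through a point of $L$ if its boundary does.

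\subsubsection{Measurements of size}
The \emph{capacity} of the ball $B^{2n}(r)$ is $\pi r^2$. The Gromov width $w(U)$ of an open set $U\subset M$ is the supremum of the capacities of the balls that embed symplectically in $U$. Following Biran \cite{Bi}, $L$ is a \emph{barrier} if $w(M\setminus L)<w(M)$. The width $w(L)$, due to Barraud and Cornea (see \cite{BaC,BC}), is the same supremum taken over the embeddings $e:B^{2n}(r)\to M$ \emph{relative to $L$}, that is, with $e^{-1}(L)=B^{2n}(r)\cap\R^n$. We also use Chekanov's invariant \cite{Che}
$$\hbar(L)=\sup_{J\in\J}\ \inf\{\omega(v)\mid v \text{ is a $J$-curve}\}.$$
It is positive for every $L$ \cite[Proposition 4.1.4]{MS}, and $\hbar(L)\ge\eta N_L$ if $L$ is monotone.

\subsubsection{Uniruling}
The Lagrangian $L$ is \emph{uniruled of order $k$} if, for each $q\in L$ and generic $J$, a non-constant $J$-disk with $\mu\le k$ passes through $q$. The pair $(M,L)$ is \emph{$(1,0)$-uniruled of order $k$} if the same holds for the points of $M\setminus L$. Our only other hypothesis on $M$ concerns its genus zero Gromov--Witten invariants, taken modulo $2$.

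\begin{dfn}\label{d:unir}
We call $M$ \emph{strongly $2$-uniruled with area $E>0$} if there is a class $a\in H_d(M;\Z_2)$, $d<2n$, such that
\begin{equation}\label{eq:GW}
\sum_{\omega(A)=E,\ 2c_1(A)=4n-d} GW(pt,a,pt;A)=1\in\Z_2 .
\end{equation}
\end{dfn}

Such an $E$ exists precisely when $[pt]*[pt]\neq0$ in quantum homology over the $\Z_2$ Novikov field. We normalize $\C P^n$ so that lines have area $1$. Then $w(\C P^n)=1$, and \eqref{eq:GW} holds with $E=1$ and $a$ the hyperplane class.

The hypothesis of \cite{BC} is stronger. Let $M$ be monotone, $\omega=2\eta c_1$ on $\pi_2(M)$, with minimal Chern number $C_M$, and let $s$ be the quantum variable of degree $-2C_M$. Then $M$ is \emph{point invertible of order $k$} if
$$[pt]*\textstyle\sum_{j\ge0}a_js^j=[M]\,s^{k/2C_M}$$
for some $a_j\in H_*(M;\Z_2)$ with $a_0\ne0$. Comparing the coefficients of $[M]$, and using $[pt]*[M]=[pt]$, we see that one of the $a_j$ satisfies Definition \ref{d:unir} with
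\begin{equation}\label{eq:Ek}
E=(k-2C_Mj)\eta\le k\eta .
\end{equation}

\subsection{Main results}
Let $L$ be monotone and $M$ point invertible of order $k$. Theorem 1.2.3 of \cite{BC} has two parts. If $L$ is not narrow, then $(M,L)$ is $(1,0)$-uniruled of order $<k$ and $w(M\setminus L)\le(k-N_L)\eta$. If $L$ is wide, then $L$ is uniruled of order $<k$ and $w(L)+2w(M\setminus L)\le2k\eta$.

\subsubsection{Geometric rigidity}
Our main theorem makes no assumption on $L$. It involves two almost complex structures, which need not be generic or related to each other.

\begin{thm}\label{t:main}
Let $M$ be strongly $2$-uniruled with area $E$ and let $L\subset M$ be any closed Lagrangian. Let $p\in M\setminus L$, $q\in L$ and $J_0,J_1\in\J$. Then there are a $J_0$-curve $v_0$ through $p$ and a $J_1$-curve $v_1$ such that
$$\omega(v_0)+\omega(v_1)\le E,$$
and such that $v_1$ passes through $q$ or has $\mu(v_1)\le1$.
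\end{thm}

Adapting $J_0$ to a ball in the complement and choosing $J_1$ independently, we obtain the following.

\begin{thm}\label{t:width}
Let $M$ be strongly $2$-uniruled with area $E$.
\begin{enumerate}[i.]
\item Every closed Lagrangian $L\subset M$ satisfies $\hbar(L)\le E/2$ and
$$w(M\setminus L)+\hbar(L)\le E .$$
\item If $L$ is monotone, or if $n=2$ and $L$ is orientable, then
\begin{equation}\label{eq:mixed}
w(L)+2w(M\setminus L)\le2E .
\end{equation}
\end{enumerate}
\end{thm}

\begin{cor}\label{c:BC}
Let $M$ be point invertible of order $k$. Then every monotone Lagrangian $L\subset M$ is uniruled of order $k-N_L$ and satisfies
$$w(M\setminus L)\le(k-N_L)\eta,\qquad w(L)+2w(M\setminus L)\le2k\eta .$$
\end{cor}

\begin{rem}\label{r:sphere}
\begin{enumerate}[a.]
\item Narrow Lagrangians exist in $\C P^n$ for all $n\ge2$ \cite[\S6.4]{BC}. Hicks \cite{Hic}, following an idea of Abouzaid and Auroux, has also constructed monotone Lagrangians which are neither wide nor narrow.
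\item One conclusion of \cite[Theorem 1.2.3]{BC} is absent from Corollary \ref{c:BC}. We get a curve of Maslov index $<k$ through each point of $M\setminus L$, but it may be a sphere. In $\C P^n$ this cannot happen, and there the whole theorem extends.
\end{enumerate}
\end{rem}

\subsubsection{Consequences in $\C P^n$}

\begin{cor}\label{c:CPn}
Let $L\subset\C P^n$ be a closed Lagrangian.
\begin{enumerate}[i.]
\item $L$ is a barrier. More precisely,
\begin{equation}\label{eq:barrier}
w(\C P^n\setminus L)\le1-\hbar(L)<1 .
\end{equation}
\item If $L$ is monotone, then $w(\C P^n\setminus L)\le1-\frac{N_L}{2n+2}\le\frac n{n+1}$. Moreover, $(\C P^n,L)$ is $(1,0)$-uniruled of some order $k_0$ and $L$ is uniruled of some order $k_1$, with $k_0+k_1\le2n+2$.
\item If $L$ is monotone or is an orientable surface, then
$$w(L)+2w(\C P^n\setminus L)\le2,\qquad w(L)+w(\C P^n\setminus L)\le\tfrac32 .$$
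\end{enumerate}
\end{cor}

The width bounds follow from Theorem \ref{t:width}, because $w(L)\le1$ and, in the monotone case, $\eta=1/(2n+2)$. The uniruling statement is proved in \S\ref{sb:cors}. The open ball of capacity $1$ embeds in $\C P^n$, so every closed Lagrangian in that ball is a barrier as well.

For monotone $L$, Biran and Cornea bounded $w(L)+w(\C P^n\setminus L)$ by $2-\frac1{n+1}$ and left open whether this is sharp. By point iii it is not when $n\ge2$. The next result shows that $\frac32$ is the optimal constant, and that the other statements above are optimal too.

\begin{prop}\label{p:sharp}
\begin{enumerate}[i.]
\item Equality holds in \eqref{eq:barrier} for $\R P^n$ and for every Lagrangian toric fibre, monotone or not. Both inequalities of Corollary \ref{c:CPn} iii are equalities for $\R P^n$.
\item For each $n\ge2$ there is a closed Lagrangian in $\C P^n$ which violates \eqref{eq:mixed}. The alternative $\mu(v_1)\le1$ in Theorem \ref{t:main} can be neither omitted nor replaced by $\mu(v_1)\le0$.
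\end{enumerate}
\end{prop}

\begin{rem}
\begin{enumerate}[a.]
\item The first barrier, $\R P^n$, was found by Biran \cite{Bi}. Besides \cite{BC}, the result closest to \eqref{eq:barrier} is due to Cieliebak and Mohnke \cite[Theorem 1.16]{CM}. They prove $w(\C P^n\setminus L)\le1-A_{\min}(L)$ when $L$ has a metric without contractible closed geodesics. Here $A_{\min}(L)\le\hbar(L)$ is the infimum of the positive values of $\omega$ on $\pi_2(\C P^n,L)$, and it vanishes when these values are dense. Inequality \eqref{eq:barrier} removes the hypothesis and replaces $A_{\min}$ by a quantity which is always positive. For other recent results on particular barriers see \cite{BS,Fa,Ga,Hin}.
\item Two earlier results which apply to all closed Lagrangians are related to Theorem \ref{t:width} i. Ziltener \cite{Zi} proved $A_{\min}(L)\le\frac12$ in $\C P^n$. Cant and Zhang \cite{CZ} bounded the spectral capacity of $L$ from below by $\hbar(L)$, by counting Floer half-cylinders through a point of $L$.
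\item Proposition \ref{p:sharp} ii rests on the Lagrangians of infinite width exhibited by Dimitroglou Rizell \cite{DR}. The index argument that we use for orientable surfaces appears in Charette's work \cite{Cha}.
\end{enumerate}
\end{rem}

\subsubsection{Lagrangian intersections}
Two non-narrow monotone Lagrangians in $\C P^n$ always meet \cite[Corollary 1.2.8]{BC}. Conjecture 2 of \cite{BC} predicts the same in every point invertible manifold. This is false.

\begin{thm}\label{t:conj}
For every $n\ge2$ there is a point invertible manifold of dimension $2n$ containing two disjoint wide monotone Lagrangians. For $n=2$ one can take two spheres in the monotone four-point blow-up of $\C P^2$.
\end{thm}

These spheres and the quantum homology of this surface are well known, see e.g.\ \cite{BM,Ev}. Our observation is that the point class is invertible modulo $2$.

\subsubsection{Method of proof}
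We open a small hole at $q$ in each of the spheres counted by \eqref{eq:GW} and let the hole grow. The resulting one-dimensional space of disks is a simple case of the moduli spaces behind the quantum module structure of \cite{BC}. For parity reasons it cannot be compact, so a bubble must appear.

The main new ingredient is the choice of almost complex structure. It equals $J_1$ along the boundary of the disk, which makes the bubble a $J_1$-curve, and it equals $J_0$ on a core region of the domain. When the core is made to exhaust the domain, what remains of the disk converges to a $J_0$-curve through $p$. Transversality is never needed for disk bubbles, which is why $L$ may be arbitrary.

\subsection{Structure of the paper}
Three analytic lemmas are collected in \S\ref{s:tools}. In \S\ref{s:moduli} we construct the moduli spaces and find the bubble. Theorems \ref{t:main} and \ref{t:width} and their corollaries are proved in \S\ref{s:proofs}. Proposition \ref{p:sharp} and Theorem \ref{t:conj} are proved in \S\ref{s:examples}. Some remaining problems are listed in \S\ref{s:open}.

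\section{Analytic tools}\label{s:tools}

We use Gromov compactness for spheres and disks as in \cite[Chapters 4, 5]{MS} and \cite{Fr}. The case of domain-dependent almost complex structures reduces to this one by passing to graphs. Fix a Riemannian metric on $M$, and put $D_R=\{z\in\C\mid|z|\le R\}$ and $D=D_1$.

\subsection{Minimal areas}
For $p\in M\setminus L$ let $\alpha(J,p)$ be the infimum of the areas of the $J$-curves through $p$. For $q\in L$ let $\beta(J,q)$ be the infimum of the areas of the $J$-curves which pass through $q$ or have $\mu\le1$. Both take values in $(0,\infty]$.

\begin{lem}\label{l:lsc}
The functions $\alpha$ and $\beta$ are lower semicontinuous in $J$, and the infima are attained when they are finite.
\end{lem}

\begin{proof}
Let $J^j\to J$ and let $v_j$ be $J^j$-curves of bounded area. A subsequence converges to a connected nodal $J$-holomorphic curve with at least one non-constant component. Total area and total Maslov index are preserved in the limit. If all the $v_j$ pass through a given point, so does some non-constant component. If $\mu(v_j)\le1$ for all $j$, then some non-constant component has $\mu\le1$.
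\end{proof}

\subsection{Opening a hole in a sphere}
The next lemma is the standard gluing theorem (compare \cite[Chapter 10]{MS}) for a sphere attached to the center of a constant disk. We recall the proof in this case. An \emph{incidence condition} on a map $u$ is an equation $u(z_0)=f(x)$, where $z_0\in\C$ and a smooth map $f:Z\to M$ are given and $x\in Z$ is an additional unknown. We say that maps $u_R:D_R\to M$ \emph{converge} to $u:S^2\to M$ as $R\to\infty$ if they converge in $C^\infty_{\rm loc}(\C)$, if $\sup_{D_R}\dist(u_R,u)\to0$, and if the additional unknowns converge.

\begin{lem}\label{l:glue}
Let $(J_z)_{z\in S^2}$ be a smooth family in $\J$ which is constant near $\infty$. Let $u:S^2\to M$ be $J_z$-holomorphic, with $u(\infty)=q\in L$ and finitely many incidence conditions. Assume that the linearization of this problem at $u$ is surjective. Then for all large $R$ there are $J_z$-holomorphic maps $u_R:(D_R,\partial D_R)\to(M,L)$, with $u_R(R)=q$ and the same incidence conditions, which converge to $u$ and have the same area and Maslov index as $u$. If the linearization is bijective, every sequence of such maps converging to $u$ eventually agrees with $u_R$.
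\end{lem}

\begin{proof}
After adding incidence conditions we may assume that the linearization is bijective. Take a chart in which $q=0$, $L=\R^n$ and $J_\infty(0)=i$. Write $z=e^{s+it}$ and $T=\log R$. Fix $r>2$ and $0<\delta<1$. We use $W^{1,r}$ and $L^r$ norms taken, on $\{s\ge0\}$, with the cylindrical metric and the weight $e^{\delta s}$.

Cutting $u$ off to $0$ on $T-1\le s\le T$ gives a map $\tilde u_R$ which solves the equation up to an error $O(e^{-(1-\delta)T})$. Let $\mathcal L_R$ be the linearization at $\tilde u_R$, with all boundary and incidence conditions imposed. It has index $0$. We claim that it is bounded below uniformly for large $R$. If not, the usual cut-off argument produces a non-zero element in the kernel of one of three limit operators, each with the weight $e^{\delta s}$:
\begin{enumerate}[a.]
\item the linearization at $u$, on sections vanishing at $\infty$;
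\item $\bar\partial$ on $\R\times S^1$;
\item $\bar\partial$ on $(-\infty,0]\times S^1$, on maps which are real along the boundary and vanish at $(0,0)$.
\end{enumerate}
The first is injective by assumption and the second because $\delta\notin\Z$. An element of the kernel of the third extends to a holomorphic map $(D,\partial D)\to(\C^n,\R^n)$. It is therefore constant, hence zero. This proves the claim. As the weight is at least $1$, the quadratic estimates are uniform in $R$. Newton iteration now gives a solution $u_R$ with $\|u_R-\tilde u_R\|\to0$, unique in a ball of fixed radius around $\tilde u_R$.

Let $u'_R$ be any solutions converging to $u$. For $s_0$ and $R$ large, they are $C^0$-small on $[s_0,T]\times S^1$ and satisfy $|\bar\partial u'_R|\le C|u'_R|\,|du'_R|$ there. Operator c is also bounded below for a weight $\delta'\in(\delta,1)$. Translate this estimate by $T$, apply it to $u'_R$ cut off near $s_0$, and absorb the quadratic term. This bounds the $\delta'$-norm of $u'_R$ independently of $R$. Together with $C^\infty_{\rm loc}$ convergence, it gives $\|u'_R-\tilde u_R\|\to0$ in the $\delta$-norm. Hence $u'_R=u_R$ for large $R$.
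\end{proof}

\subsection{Weak boundary conditions}
The following regularity statement is of a familiar kind. We prove it in the form needed in \S\ref{s:proofs}.

\begin{lem}\label{l:reg}
Let $J\in\J$ and let $u:\operatorname{Int}D\to M$ be $J$-holomorphic of finite area. If $h=\dist(u,L)$ belongs to $W^{1,2}_0(D)$, then $u$ extends to a smooth map $(D,\partial D)\to(M,L)$.
\end{lem}

\begin{proof}
Write $z=e^{-s-it}$ and $e(s)=\int_{(0,s)\times S^1}|du|^2$, so that $e(s)\to0$ as $s\to0$. For small $s$ we have
\begin{equation}\label{eq:two}
\int_{S^1}h(s,t)^2\,dt\le s\,e(s),\qquad |du(s,t)|^2\le\frac{C\,e(2s)}{s^2}.
\end{equation}
The first inequality holds because $h$ has zero trace and $|dh|\le|du|$. The second is the mean value inequality \cite[Lemma 4.3.1]{MS}. On an arc of length $s$ in $\{s\}\times S^1$, the mean of $h^2$ is thus at most $e(s)$, and the oscillation of $h$ is at most $C\sqrt{e(2s)}$. So $h(s,\cdot)\to0$ uniformly as $s\to0$.

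On a Weinstein neighborhood of $L$ we have $\omega=d\theta$ with $|\theta|\le C\dist(\cdot,L)$. By \eqref{eq:two} and the Cauchy--Schwarz inequality,
$$\Bigl|\int_{\{s\}\times S^1}u^*\theta\Bigr|\le C\bigl(s\,e(s)\,e'(s)\bigr)^{1/2}.$$
Since $e'$ is integrable, the right side tends to $0$ along some sequence $s\to0$. Stokes' theorem and tameness then give $e(s)\le C(s\,e(s)\,e'(s))^{1/2}$. Hence $\gamma e(s)\le se'(s)$ for some $\gamma>0$, and so $e(s)\le Cs^\gamma$.

By \eqref{eq:two} we also have $|du|\le C/s$. The integral of $|du|^{2+\gamma/2}$ over $\{2^{-j-1}<s<2^{-j}\}$ is therefore $O(2^{-j\gamma/2})$, and $u\in W^{1,2+\gamma/2}(D)$. It follows that $u$ is continuous on $D$ and maps $\partial D$ to $L$. It is smooth by elliptic regularity \cite[Theorem B.4.1]{MS}.
\end{proof}

\section{The moduli spaces}\label{s:moduli}

Fix $p\in M\setminus L$ and $q\in L$. Let $a$, $d$, $E$ be as in Definition \ref{d:unir} and put $m=4n-d$. By Thom's theorem, $a$ is represented by a smooth map $f:Z\to M$ from a closed $d$-manifold. As $d<2n$, we may assume $p,q\notin f(Z)$.

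Let $\J_+\subset\J$ consist of the structures having no holomorphic sphere of area $\le E$ with $c_1<0$. It is open, by Gromov compactness. By semipositivity, a simple sphere with $c_1<0$ lies in a moduli space of virtual dimension $2n-6+2c_1\le-2$. Such spheres do not occur along a generic path \cite[\S3.1, \S6.4]{MS}. Thus, for a dense set of pairs $(J_0,J_1)$, there is a smooth path $(J_\tau)_{\tau\in[0,1]}$ in $\J_+$ joining $J_0$ to $J_1$. In this section we fix such a path, as well as an integer $\nu\ge2$.

\subsection{Construction}
Our domains are the disks $D_R$, $1\le R<\infty$, and the sphere $D_\infty=\C\cup\{\infty\}$. Each carries the marked points $0$, $1$ and $R$. A point $z\in D_R$ is \emph{outer} if $|z|\ge\min\{R,\nu+1\}$, and \emph{inner} otherwise. The point $0$ is always inner, and $1$ is inner when $R>1$.

Choose a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put
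$$\tau(R,z)=1-\chi(|z|-\nu)\,\chi\bigl(\nu(|z|-R)+1\bigr).$$
Then $\tau=1$ at outer points, $\tau$ does not depend on $R$ for $R\ge\nu+2$, and
\begin{equation}\label{eq:core}
\tau(R,z)=0\quad\text{for }|z|\le\min\{R-1/\nu,\ \nu\}.
\end{equation}
A smooth family $\mathbf J=(J_{R,z})$ in $\J_+$, where $1\le R<\infty$ and $z\in D_R$, is \emph{$\nu$-admissible} if:
\begin{enumerate}[a.]
\item $J_{R,z}=J_1$ whenever $z$ is outer;
\item $J_{R,z}$ does not depend on $R$ for $R\ge\nu+2$;
\item $\mathbf J$ is within $1/\nu$ of the family $(J_{\tau(R,z)})$ in the $C^\nu$ norm, taken in all variables.
\end{enumerate}
By a and b, such a family extends to $R=\infty$. We consider the equation
\begin{equation}\label{eq:CR}
u:(D_R,\partial D_R)\to(M,L),\qquad du+J_{R,z}(u)\circ du\circ i=0 ,
\end{equation}
with no boundary condition if $R=\infty$. Its solutions have non-negative area. For $1<R\le\infty$, let $\M_R$ be the set of pairs $(u,x)$, where $u$ solves \eqref{eq:CR}, $x\in Z$, and
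$$u(0)=p,\quad u(1)=f(x),\quad u(R)=q,\quad\omega(u)=E,\quad\mu(u)=m .$$

We will need only the following features of the limits of such maps.

\begin{dfn}\label{d:conf}
A \emph{configuration} consists of $R\in[1,\infty]$, a solution $u$ of \eqref{eq:CR} (possibly constant), and finitely many \emph{bubbles}. Each bubble lies over a point $z\in D_R$ and is a $J_{R,z}$-curve. It is a sphere if $|z|<R$. Let $K_z$ be the union of $\{u(z)\}$ and the images of the bubbles over $z$. We require:
\begin{enumerate}[i.]
\item the total area is $E$ and the total Maslov index is $m$;
\item every $K_z$ is connected, $K_0$ contains $p$, and $K_1$ meets $f(Z)$;
\item either some bubble over $z=R$ passes through $q$, or there is no bubble over $z=R$ and $u(R)=q$.
\end{enumerate}
A bubble is \emph{essential} if it lies over an outer point, and it passes through $q$ or has $\mu\le1$.
\end{dfn}

An essential bubble is a $J_1$-curve, so its area is at least $\beta(J_1,q)$.

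Let $(u_j,x_j)\in\M_{R_j}$ with $R_j\to R\in[1,\infty]$. A subsequence has a Gromov limit, and discarding its constant bubbles gives a configuration. When $R=\infty$, all the components coming from the region $|z|\to\infty$, including those which carry the boundary, are regarded as lying over $z=\infty$. They are $J_1$-holomorphic by condition a.

\subsection{Transversality}
A \emph{$J$-chain from $y$ to $y'$} is a sequence $\sigma_1,\dots,\sigma_j$ of simple $J$-spheres with pairwise distinct images, each taken modulo $\C^*$, such that
$$\sigma_1(0)=y,\qquad\sigma_i(\infty)=\sigma_{i+1}(0),\qquad\sigma_j(\infty)=y'.$$
The empty chain is allowed and means $y=y'$. A \emph{reduced configuration} consists of $R\in(1,\infty]$, a solution $u$ of \eqref{eq:CR} with $u(R)=q$, a point $x\in Z$, a $J_{R,0}$-chain from $u(0)$ to $p$, and a $J_{R,1}$-chain from $u(1)$ to $f(x)$. Its area and Maslov index are not prescribed.

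\begin{lem}\label{l:trans}
There is a $\nu$-admissible family with the following properties.
\begin{enumerate}[i.]
\item The reduced configurations with $R<\infty$, with $l$ spheres in the two chains and with total Maslov index $m'$, form a transversally cut out manifold of dimension
$$1-(m-m')-2l .$$
The same holds for $R=\infty$, with dimension one less.
\item If $l=0$ and $m'=m$, then for no inner point $z$ does a non-constant $J_{R,z}$-sphere with $c_1=0$ pass through $u(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
We perturb $(J_{\tau(R,z)})$ among admissible families. By the Sard--Smale theorem it suffices to check that the universal moduli spaces are cut out transversally. For any given $R$, conditions a and b allow arbitrary variations of $J_{R,z}$ with compact support in the set of inner points. We use three facts.

First, suppose that $u$ is non-constant. Then $du\ne0$ on a dense set. Since $J_{R,z}$ depends on $z$, variations supported over any small open set of inner points make the linearization of \eqref{eq:CR} surjective, even with prescribed variations of $u(0)$, $u(1)$ and $u(R)$. This is the unique continuation argument of \cite[\S3.4, \S6.7]{MS}, and it does not need $u$ to be simple.

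Second, suppose that $u$ is constant, so that $u\equiv q$. An element $\xi$ of the kernel of the linearization is a $J_{R,z}(q)$-holomorphic map to $T_qM$ with boundary in $T_qL$. It has zero area by Stokes' theorem, so it is constant by tameness. The dimension of the kernel thus equals the index. Hence $u$ is regular and the condition $u(R)=q$ is transverse. In this case both chains are non-empty, since $q\ne p$ and $q\notin f(Z)$.

Third, consider finitely many simple $J_{R,z}$-spheres with distinct images, where $z$ is inner. Variations of $J_{R,z}$ make their linearized equations surjective, with prescribed variations of their values at $0$ and $\infty$ \cite[Proposition 3.4.2 and its proof]{MS}. These variations may be supported away from $u(z)$. They then extend to variations of $\mathbf J$ supported near $z$ and away from the graph of $u$, so they affect no other equation.

Together these facts give transversality in i, and also in ii, where we may take the sphere to be simple.

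It remains to count dimensions. For $R<\infty$, the triples $(R,u,x)$ have dimension $1+n+\mu(u)+d$. The conditions at $0$, $1$ and $R$ have codimensions $2n$, $2n$ and $n$. This leaves $1+\mu(u)-m$. For $R=\infty$ we get $2n+\mu(u)+d-6n=\mu(u)-m$. Each sphere $\sigma$ in a chain adds $2n+\mu(\sigma)-2$ parameters and $2n$ conditions. This proves i. In ii, the point $z$ adds $2$ parameters, the sphere with one marked point adds $2n-4$, and the incidence imposes $2n$ conditions. The dimension is thus at most $-1$.
\end{proof}

\subsection{Compactness and the parity argument}

\begin{prop}\label{p:bubble}
For a family as in Lemma \ref{l:trans}, some configuration has an essential bubble.
\end{prop}

\begin{proof}
Suppose not. We first show that every configuration has $R>1$ and has no bubbles at all.

By Definition \ref{d:conf} iii, there is no bubble over $z=R$, and $K_R=\{q\}$. As $K_1$ meets $f(Z)$ and $q\notin f(Z)$, we have $R>1$. Bubbles over outer points have $\mu\ge2$, since they are not essential. Bubbles over inner points are spheres with $c_1\ge0$, since $J_{R,z}\in\J_+$.

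Replace the bubbles over $0$ by their underlying simple spheres. Among these, choose a shortest sequence leading from $u(0)$ to $p$ in which consecutive spheres meet. It exists because $K_0$ is connected. By minimality the images are distinct and the two junction points on each sphere are distinct, so after reparametrization this is a chain. In the same way choose a chain over $1$ from $u(1)$ to a point $f(x)$. Discard all other bubbles. The result is a reduced configuration with $m'\le m$.

Lemma \ref{l:trans} i now gives $l=0$ and $m-m'\le1$. Since $l=0$, the number $m-m'$ is the sum of the Maslov indices of all the original bubbles. So they are all spheres with $c_1=0$ over inner points, and $m'=m$. If there were a bubble over some $z$, one of the bubbles over $z$ would contain $u(z)$, by connectedness of $K_z$. This contradicts Lemma \ref{l:trans} ii. So there are no bubbles.

In particular, no nodal sphere satisfies the conditions defining $\M_\infty$, and $\M_\infty$ is a finite, transversally cut out set. Its cardinality is therefore stable under small perturbations of $(J_{\infty,z})$. Three-point Gromov--Witten invariants may be computed with generic domain-dependent structures \cite[\S7.3]{MS}. So $\#\M_\infty$ is odd, by \eqref{eq:GW}.

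As there is no bubbling, any sequence in $\M_{R_j}$ with $R_j\to\infty$ has a subsequence converging to an element of $\M_\infty$ in the sense of Lemma \ref{l:glue}. That lemma then gives $\#\M_R=\#\M_\infty$ for all large $R$.

Finally, $\M=\bigcup_{1<R<\infty}\M_R$ is a one-dimensional manifold. Let $R_*$ be a large regular value of the function $R$ on $\M$. The set $\{R\le R_*\}\subset\M$ is compact, because configurations have no bubbles and none has $R=1$. It is thus a compact one-manifold whose boundary $\M_{R_*}$ has an odd number of points. This is impossible.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:main}}
By Lemma \ref{l:lsc}, the theorem is equivalent to
\begin{equation}\label{eq:ab}
\alpha(J_0,p)+\beta(J_1,q)\le E ,
\end{equation}
and it suffices to prove this for the dense set of pairs $(J_0,J_1)$ considered in \S\ref{s:moduli}.

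For each $\nu\ge2$, Proposition \ref{p:bubble} provides a $\nu$-admissible family $(J^\nu_{R,z})$ and a configuration with an essential bubble. Let $u_\nu:D_{R_\nu}\to M$ be its solution of \eqref{eq:CR}. In particular $\beta(J_1,q)\le E$. Put $E'=E-\beta(J_1,q)$. Then $u_\nu$ and the bubbles over inner points have total area at most $E'$. Assume, for a contradiction, that
\begin{equation}\label{eq:no}
\text{no $J_0$-curve of area $\le E'$ passes through $p$.}
\end{equation}

If the $\nu$-th configuration has bubbles over $0$, then one of them contains $p$, as $K_0$ is connected. Since $J^\nu_{R_\nu,0}\to J_0$, Lemma \ref{l:lsc} and \eqref{eq:no} exclude this for large $\nu$. So we may assume $u_\nu(0)=p$ for all $\nu$.

Pass to a subsequence with $R_\nu\to R\in[1,\infty]$. By \eqref{eq:core} and condition c, $J^\nu_{R_\nu,z}\to J_0$ with all derivatives on compact subsets of $\Omega=\{z\in\C\mid|z|<R\}$. For large $\nu$ all the structures $J^\nu_{R_\nu,z}$ are $C^0$-close to the compact path $(J_\tau)$. They are therefore uniformly tame, and
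\begin{equation}\label{eq:energy}
\int_{D_{R_\nu}}|du_\nu|^2\le C
\end{equation}
with $C$ independent of $\nu$.

We apply Gromov compactness in the interior \cite[\S4.6, \S4.7]{MS}. A subsequence of $u_\nu$ converges in $C^\infty_{\rm loc}(\Omega\setminus S)$, with $S$ finite, to a $J_0$-holomorphic map $u:\Omega\to M$ of area $\le E'$. At each $z\in S$ there forms a non-empty connected union of non-constant $J_0$-spheres, of total area $\le E'$, which contains both $u(z)$ and $\lim u_\nu(z)$. By \eqref{eq:no}, none of these spheres contains $p$. Hence
$$0\notin S,\qquad u(0)=p,\qquad u(z)\ne p\ \text{ for all }z\in S .$$

\emph{Case 1: $R<\infty$.} The functions $h_\nu(z)=\dist(u_\nu(R_\nu z),L)$ on $D$ are Lipschitz and vanish on $\partial D$. By \eqref{eq:energy} they are bounded in $W^{1,2}_0(D)$. They converge almost everywhere to $\dist(u(Rz),L)$, so this function belongs to $W^{1,2}_0(D)$. By Lemma \ref{l:reg}, $u$ extends to a $J_0$-holomorphic disk with boundary on $L$. It is non-constant because $u(0)=p\notin L$. This contradicts \eqref{eq:no}.

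\emph{Case 2: $R=\infty$.} By removal of singularities, $u$ extends to a $J_0$-sphere through $p$. By \eqref{eq:no}, $u\equiv p$. Hence $S=\emptyset$ and $u_\nu(1)\to p$. But $p\notin f(Z)$, while $K_1$ is connected and meets $f(Z)$. So for large $\nu$ there is a bubble over the inner point $1$ which contains $u_\nu(1)$. It is a $J^\nu_{R_\nu,1}$-sphere of area $\le E'$, and $J^\nu_{R_\nu,1}\to J_0$. A Gromov limit of these spheres has a non-constant component through $p$. This again contradicts \eqref{eq:no}, and proves \eqref{eq:ab}. \qed

\subsection{Proof of Theorem \ref{t:width}}\label{sb:width}
We use the standard area estimates (see \cite[\S1.1.2]{BC}). Suppose that $J$ is standard on a symplectic ball of capacity $c$, and let $v$ be a $J$-curve through its center. If the ball is disjoint from $L$, then $\omega(v)\ge c$. If it is relative to $L$, then $\omega(v)\ge c/2$.

Take a ball of capacity $c$ in $M\setminus L$ with center $p$, and choose $J_0$ standard on it. Theorem \ref{t:main} gives, for every $J_1$, a $J_1$-curve of area at most $E-c$. Hence $\hbar(L)\le E-c$. Taking instead $J_0=J_1$ arbitrary, we find a curve of area at most $E/2$. This proves i.

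For ii, keep the ball of capacity $c$. We claim that for all $J_1$ and $q$ there is a $J_1$-curve \emph{through $q$} of area at most $E-c$. If $L$ is monotone, every curve has $\mu\ge2$, and the claim follows from Theorem \ref{t:main}.

Now let $n=2$. For generic $J_1$ all simple curves are regular. Their moduli spaces have dimension $\mu-1$ for disks and $\mu-2$ for spheres, so they all have $\mu\ge1$. Every non-constant sphere covers a simple one. By Lazzarini's theorem \cite{La}, the class of a non-constant disk is a non-empty sum of classes of simple disks. Thus every $J_1$-curve has $\mu\ge1$. If $L$ is orientable, Maslov indices are even, so $\mu\ge2$. The claim follows for generic $J_1$, and then for all $J_1$ by Gromov compactness.

Finally, take a ball of capacity $b$ relative to $L$, with center $q$. It may meet the first ball. Choose $J_1$ standard on it. The claim gives $b/2\le E-c$, which is \eqref{eq:mixed}. \qed

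\subsection{Proofs of the corollaries}\label{sb:cors}
The inequalities of Corollary \ref{c:BC} follow from Theorem \ref{t:width}, from \eqref{eq:Ek}, and from $\hbar(L)\ge\eta N_L$. For the uniruling, fix $q\in L$. Take $J$ generic, so that all simple $J$-spheres are regular and $q$ is a regular value of their evaluation at $\infty$. Apply Theorem \ref{t:main} with $J_1=J$. Since $\mu(v_0)\ge N_L$, the curve $v_1$ has $\mu(v_1)\le k-N_L$, and by monotonicity it passes through $q$. If $v_1$ is a disk, we are done. If it is a sphere, Lemma \ref{l:glue} turns its underlying simple sphere into a $J$-disk through $q$ of Maslov index at most $\mu(v_1)$.

For Corollary \ref{c:CPn} ii, put
$$k_0=\sup_{J,p}\alpha(J,p)/\eta,\qquad k_1=\sup_{J,q}\beta(J,q)/\eta .$$
By \eqref{eq:ab}, these are positive multiples of $N_L$ with $k_0+k_1\le2n+2$. The curves realizing $\alpha$ and $\beta$ thus have area less than $1$, so they are disks. Those realizing $\beta$ pass through $q$, by monotonicity. \qed

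\section{Examples and computations}\label{s:examples}

\subsection{Proof of Proposition \ref{p:sharp}}
On $\C P^n$ put $x_i=|z_i|^2/\sum_j|z_j|^2$. For $0\le c<1$, the set $\{x_i>c\}$ is an open symplectic ball of capacity $1-c$.

i. Let $T=\{x_i=a_i,\ 0\le i\le n\}$, where $a_i>0$ and $\sum a_i=1$. A disk with boundary on $T$ has area $\sum m_ia_i$, where $m_i$ is its intersection number with $\{z_i=0\}$ (see \cite{CO}). If it is holomorphic for the standard structure, then all $m_i\ge0$. Hence $\hbar(T)\ge\min a_i$. On the other hand, $T$ misses each ball $\{x_i>a_i\}$, so $w(\C P^n\setminus T)\ge1-\min a_i$. Thus \eqref{eq:barrier} is an equality.

For $\R P^n$ we have $\hbar\ge\eta N_L=\frac12$. It is known that $w(\R P^n)=1$ and $w(\C P^n\setminus\R P^n)=\frac12$ \cite{Bi}, \cite[\S1.2.2]{BC}. This gives the remaining equalities.

ii. For each $n\ge2$ there is a closed Lagrangian $L'\subset\C^n$ which admits relative balls of arbitrarily large capacity \cite[Proposition 1.4 and \S1.2.1]{DR}. The examples are built from the Lagrangian caps of \cite{EEMS} for $n\ge3$, and from those of \cite{Lin} for $n=2$, where they are non-orientable.

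Let $L'$ lie in the open round ball of capacity $c$. Choose a relative ball of capacity $b>2c$, and let it lie in the concentric open round ball of capacity $C>c$. Rescale areas by $1/C$ and identify the last ball with $\{x_0>0\}\subset\C P^n$. The image $L$ of $L'$ has $w(L)\ge b/C$. It lies in $\{x_0>1-c/C\}$, and so it misses the ball $\{x_1>c/C\}$. Therefore
$$w(L)+2w(\C P^n\setminus L)\ge2+\frac{b-2c}{C}>2 .$$
If Theorem \ref{t:main} held with $\mu(v_1)\le0$, the argument of \S\ref{sb:width} would prove \eqref{eq:mixed} for all surfaces, orientable or not. The case $n=2$ of our example excludes this. \qed

\subsection{Proof of Theorem \ref{t:conj}}
Consider the surfaces
$$X_\epsilon=\bigl\{([\lambda:\kappa],[x:y:z])\in\C P^1\times\C P^2\ \big|\ \lambda xy+\kappa\bigl(z^2-\epsilon(x^2+y^2)\bigr)=0\bigr\},$$
with the restriction $\omega$ of $\omega_{\rm FS}\oplus\omega_{\rm FS}$. For $\epsilon\ne0$, $X_\epsilon$ is the blow-up of $\C P^2$ at the four base points of a pencil of conics, no three of which are collinear. By adjunction its anticanonical bundle is $\mathcal O(1,1)$. So $[\omega]=c_1$, and the minimal Chern number is $1$.

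\emph{The Lagrangians.} The surface $X_0$ has exactly two singular points, given by $\lambda=z=xy=0$. Near the one where $\kappa=x=1$, the family is given by $\epsilon=(\lambda y+z^2)/(1+y^2)$. This function has a non-degenerate critical point, and the other singular point is symmetric. For small $\epsilon>0$, the two vanishing cycles are Lagrangian spheres $L_0,L_1$ in $X=X_\epsilon$ \cite[\S16]{Se}. They lie near different points, so they are disjoint.

Being simply connected, each $L_i$ is monotone with $N_{L_i}=2$. For a Morse function with two critical points, the pearl complex of $L_i$ is concentrated in even degrees, so its differential vanishes. This complex computes Floer homology \cite[\S2.2]{BC}. Hence $L_i$ is wide.

\emph{The point class.} Let $\ell$ be the class of a line and $e_1,\dots,e_4$ the exceptional classes. Let $c=3\ell-\sum e_i$ be the class dual to $c_1$. We compute $[pt]*c$ over $\Z$ and then reduce modulo $2$. For degree reasons only classes $A$ with $c_1(A)\in\{1,2,3\}$ can contribute.

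If $c_1(A)=1$, the relevant invariant is $GW(pt,c,[X];A)=0$. If $c_1(A)=2$, the divisor axiom gives $GW(pt,c,b;A)=2\,GW(pt,b;A)$ for all $b\in H_2(X)$, which is even.

If $c_1(A)=3$, the contribution is $3\,GW(pt,pt;A)\,[X]s^3$. The spheres counted here are simple, so the adjunction inequality gives $A^2\ge1$. The Hodge index theorem gives $5A^2\le9$. Hence $A^2=1$. Writing $A=j\ell-\sum m_ie_i$, we get
$$\textstyle\sum m_i=3j-3,\qquad\sum m_i^2=j^2-1 .$$
By Cauchy--Schwarz, $9(j-1)^2\le4(j^2-1)$, so $j\in\{1,2\}$. The solutions are $\ell$ and the four classes $2\ell-e_{i_1}-e_{i_2}-e_{i_3}$ with distinct indices. Each has $GW(pt,pt;A)=1$: there is one line through two points and one conic through five. Altogether,
$$[pt]*c\equiv15\,[X]s^3\equiv[X]s^3\pmod2 .$$
So $X$ is point invertible of order $6$.

For $n>2$, take $X\times(S^2)^{n-2}$, where each sphere has area $2$, and the products of $L_0$ and $L_1$ with $n-2$ equators. The manifold is point invertible by the product formula for Gromov--Witten invariants. The two Lagrangians are disjoint and monotone, and they are wide by the K\"unneth formula. \qed

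\section{Open questions}\label{s:open}

Three problems are not settled by our arguments.

The first was mentioned in Remark \ref{r:sphere} b. If $L$ is narrow and $M$ is an arbitrary point invertible manifold of order $k$, is $(M,L)$ always $(1,0)$-uniruled of order $<k$, by disks?

The second is whether \eqref{eq:mixed} holds for all Lagrangian tori when $n\ge3$. The construction in Proposition \ref{p:sharp} ii starts from a Lagrangian of infinite width in $\C^n$, whereas tori in $\C^n$ have finite width by a theorem of Borman and McLean \cite{BoM}.

The third is the question of Cant and Zhang \cite{CZ} on the supremum of $\hbar(L)$, computed in $\C^n$, over the Lagrangians in the ball of capacity $1$. Theorem \ref{t:width} and the example of $\R P^n$ show that the corresponding supremum in $\C P^n$ is $\frac12$. The small disks we find may cross the hyperplane at infinity, so this does not answer their question.

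\end{document}
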